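# Irregular dispersion prevents supercritical blow-up for the nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $i\partial_tu+\dot w(t)\Delta u\pm|u|^{2\sigma}u=0$ on $\mathbb R^d$ for energy-subcritical powers and arbitrary $H^1$ data. For irregular $w$, large-data global existence was known only up to the mass-critical power $\sigma=2/d$. We prove that white noise dispersion prevents blow-up almost surely for $\sigma\le 3/d$. This includes the focusing cubic equation on $\mathbb R^3$. For almost every continuous modulation we prove global well-posedness for all $\sigma<4/d$, the range that has been conjectured for white noise. We also show that no amount of irregularity suffices when $\sigma>4/d$.

## 1. Introduction

Let $w$ be a continuous real function with $w_0=0$, let $\mu=\pm1$, and put $f(z)=|z|^{2\sigma}z$. Consider
$$i\partial_tu+\dot w\,\Delta u+\mu f(u)=0,\qquad u(0)=u_0\in H^1(\mathbb R^d).\tag{1.1}$$
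With $S(a)=e^{ia\Delta}$, a solution is a function $u\in C([0,T);H^1)$ satisfying, in $H^{-1}$,
$$u(t)=S(w_t)u_0+i\mu\int_0^tS(w_t-w_s)f(u(s))\,ds .$$
For a Brownian motion $w=W$, this is the equation with white noise dispersion, $i\,du+\Delta u\circ dW+\mu f(u)\,dt=0$. Throughout we assume
$$\sigma\ge 2/d,\qquad (d-2)\sigma<2.\tag{1.2}$$
For $w_t=t$ and $\mu=1$, there are solutions that blow up for every such $\sigma$ [13].

The aim of the theory of modulated dispersion is to show that an irregular $w$ improves an equation. The strongest results, such as those of Chapouto, Gubinelli, Li, Li and Oh [4] and of Robert [16], use a lower bound on a resonance function. Equation (1.1) is resonant, and the basic question for it is whether irregularity prevents blow-up.

### Previous results

- De Bouard and Debussche [7] proved global well-posedness for $w=W$ and $\sigma<2/d$.
- Debussche and Tsutsumi [8] reached the mass-critical case $d=1$, $\sigma=2$.
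- Chouk and Gubinelli [6], Duboscq and Réveillac [9] and Robert [15] extended the mass-critical result to other modulations and dimensions. Robert also transferred the usual local theory to (1.1), and showed that irregularity does not enlarge the range of Strichartz estimates.
- For higher powers there are small-data global results [10].

On numerical evidence, Belaouar, de Bouard and Debussche [1] conjectured that for $d=1$ and $w=W$ solutions are global for all $\sigma<4$; see also [15, 17]. In dimension $d$, the Brownian scaling $u\mapsto\lambda^{2/\sigma}u(\lambda^4t,\lambda x)$ suggests the threshold $4/d$.

To my knowledge, no large-data global result was known for any $\sigma>2/d$, for Brownian motion or for any other irregular modulation. The difficulty is that the energy is not conserved, while the mass does not control the local theory.

### New results

**Theorem 1 (white noise dispersion).** Assume (1.2) and $\sigma\le3/d$, and let $w=W$ be a standard Brownian motion. For every $u_0\in H^1(\mathbb R^d)$, the solution of (1.1) is almost surely global. For all $k\ge1$ and $T>0$,
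$$\mathbb E\sup_{t\le T}\|\nabla u(t)\|_2^{2k}\le Ce^{CT}\big(1+\|\nabla u_0\|_2\big)^{2k},$$
where $C$ depends only on $d,\sigma,k$ and $\|u_0\|_2$.

This covers the cubic equation on $\mathbb R^3$, powers up to the septic on $\mathbb R$, and all of (1.2) when $d\ge6$.

As in [2, 4], $w$ is *$(\rho,\gamma)$-irregular* on $[0,T]$ if, for all intervals $I\subset[0,T]$ and all $\xi\in\mathbb R$,
$$\Big|\int_Ie^{i\xi w_t}\,dt\Big|\le C|I|^\gamma\langle\xi\rangle^{-\rho}.$$
It is *infinitely irregular* if this holds for all $\rho<\infty$ and $\gamma<1$. Almost every continuous function, in the sense of prevalence, is infinitely irregular [12].

**Theorem 2 (pathwise result).** Assume (1.2). Let $w$ be $(\rho,\gamma)$-irregular on $[0,T]$ with $\rho>2$ and $\frac12\le\gamma<1$, and suppose
$$\sigma\le\frac4d\cdot\frac{\rho}{\rho+1-\gamma}.$$
Then for every $u_0\in H^1$ the solution exists on $[0,T]$, and
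$$\sup_{t\le T}\|\nabla u(t)\|_2\le C\big(1+\|\nabla u_0\|_2\big),$$
where $C$ depends on $u_0$ only through $\|u_0\|_2$. In particular, **if $w$ is infinitely irregular, no solution blows up for any $\sigma<4/d$.**

Fractional Brownian motion with Hurst index $H$ is almost surely $(\rho,\gamma)$-irregular for every $\rho<1/(2H)$ and some $\gamma>\frac12$ [2]. For $H<\frac14$, Theorem 2 therefore covers $d\sigma<4/(1+H)$, with one null set for all data.

**Theorem 3 ($4/d$ is sharp).** Assume (1.2) and $\sigma>4/d$. For every nonzero Schwartz function $u_0$ there is an infinitely irregular $w$ for which the solution blows up in finite time.

The Brownian conjecture is not settled here in full. The range $3/d<\sigma<4/d$ remains open for $w=W$ (see Section 6).

### Method

The derivative of the kinetic energy along (1.1) is a multiple of the derivative of the potential energy along the *free* flow. An irregular $w$ averages this derivative out.

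For Theorem 2 we integrate by parts against the local time and use the sewing argument of [14]. Brownian local time is not differentiable, so for Theorem 1 we add a corrector, in the spirit of the Itô–Tanaka trick [11]. Its errors are controlled by a space-time estimate for the nonlinear solution, (3.5) below. This is the main step: it holds on time intervals whose length depends only on the mass, far beyond the reach of the local theory.

Theorem 3 combines a virial argument with the approximation of an averaged equation by fast oscillation, as in the theory of relaxed controls. For the averaged Gabitov–Turitsyn equation on $\mathbb R$, which has a conserved energy, virial blow-up for $\sigma>4$ is due to Choi, Hong and Lee [5].

## 2. Local theory and the basic identity

Write $\beta(r)=d(\frac12-\frac1r)$ and
$$\nu=d\sigma,\qquad p=2\sigma+2,\qquad \alpha=\beta(p)=\nu/p,\qquad q=2/\alpha .$$
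By (1.2), $0<\alpha<1$ and $2<q\le p$. Also $\alpha(p-q)=\nu-2$. Set
$$K(\phi)=\|\nabla\phi\|_2^2,\qquad P(\phi)=\|\phi\|_p^p,\qquad \|\phi\|_{r,\lambda}=\|\phi\|_r+\lambda^{-1}\|\nabla\phi\|_r .$$
For $2\le r\le\infty$ with $\beta=\beta(r)<1$, we use the dispersive, Gagliardo–Nirenberg and Strichartz inequalities [3]:
$$\|S(a)\phi\|_r\le|a|^{-\beta}\|\phi\|_{r'},\qquad \|\phi\|_r\lesssim\|\phi\|_2^{1-\beta}\|\nabla\phi\|_2^\beta,\qquad \|S(a)\phi\|_{L^{2/\beta}_aL^r_x}\lesssim\|\phi\|_2 .\tag{2.1}$$

The local time $L_I$ is defined by $\int_Ih(w_t)\,dt=\int h(a)L_I(a)\,da$. In this section we assume that it exists, and that $\ell(I):=\|L_I\|_\infty$ tends to $0$ as $|I|\to0$, uniformly on bounded time intervals. For Brownian motion this holds almost surely, because its local time is jointly continuous. For the paths in Theorems 2 and 3 it follows from (4.1).

For $0\le\varepsilon\le1$ let $J=e^{\varepsilon\Delta}$ and $f_\varepsilon(u)=Jf(Ju)$. The operator $J$ is self-adjoint, commutes with $S(a)$, and is a contraction on every $L^r$. We consider (1.1) with $f_\varepsilon$ in place of $f$. For $v_t=S(-w_t)u_t$ the equation reads
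$$\dot v=i\mu S(-w_t)f_\varepsilon(S(w_t)v).\tag{2.2}$$
A solution has $v\in C_tH^1\cap C^1_tH^{-1}$, and pairing (2.2) with $v$ shows that the mass is conserved.

The next lemma is Kato's argument; compare [15]. We need its dependence on $\lambda$.

**Lemma 4.** For each $M\ge1$ there are $c,C>0$, independent of $\varepsilon$, with the following property. Suppose $\lambda\ge1$, $I=[t_0,t_1]$, $\|u(t_0)\|_{2,\lambda}\le M$ and $\lambda^{\nu-2}\ell(I)\le c$. Then there is a unique solution on $I$, and for $s<t$ in $I$,
$$\|v_t\|_{2,\lambda}\le2M,\qquad \|v_t-v_s\|_{2,\lambda}\le C\lambda^{\nu-2}\ell([s,t]).\tag{2.3}$$

*Proof.* Write $\ell=\ell(I)$. The map $h\mapsto h\circ w$ has norm at most $\ell^{1/q}$ from $L^q(\mathbb R)$ to $L^q(I)$. Hence
$$\|S(w_t)\phi\|_{L^q_IL^p}\lesssim\ell^{1/q}\|\phi\|_2 .$$
By the same fact, its dual, and the Hardy–Littlewood–Sobolev inequality, the kernel $|w_t-w_s|^{-\alpha}$ maps $L^{q'}(I)$ to $L^q(I)$ with norm $\lesssim\ell^{2/q}$. So $\mathcal DF=\int_{t_0}^tS(w_t-w_s)F(s)\,ds$ satisfies
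$$\|\mathcal DF\|_{C_IL^2}+\ell^{-1/q}\|\mathcal DF\|_{L^q_IL^p}\lesssim\ell^{1/q}\|F\|_{L^{q'}_IL^{p'}}.\tag{2.4}$$
Hölder's inequality and (2.1) give
$$\|f_\varepsilon(u)\|_{p',\lambda}\lesssim\|u\|_p^{p-2}\|u\|_{p,\lambda},\qquad \|u\|_p^{p-2}\lesssim\lambda^{\nu-2}\|u\|_{2,\lambda}^{p-q}\|u\|_p^{q-2},$$
$$\|f_\varepsilon(u)-f_\varepsilon(\tilde u)\|_{p'}\lesssim\big(\|u\|_p^{p-2}+\|\tilde u\|_p^{p-2}\big)\|u-\tilde u\|_p .$$
Consider the ball of radius $C_*M$, with $C_*$ a large constant, for the norm
$$\sup_I\|u\|_{2,\lambda}+\ell^{-1/q}\big\|\|u\|_{p,\lambda}\big\|_{L^q(I)} .$$
It is complete for the weaker norm on the left of (2.4). On this ball, both the size of $\mathcal Df_\varepsilon(u)$ and its Lipschitz constant in the weaker norm are $O_M(\lambda^{\nu-2}\ell)$. For small $c$ we obtain a fixed point in $C_IH^1$ with $\|v_t-v_{t_0}\|_{2,\lambda}\le C\lambda^{\nu-2}\ell\le M$.

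For uniqueness, let $u,\tilde u$ be solutions on $[0,T]$ with parameters $\varepsilon',\varepsilon$, both bounded by $B$ in $H^1$. On any subinterval $I$,
$$\|f_\varepsilon(u)-f_\varepsilon(\tilde u)\|_{L^{q'}_IL^{p'}}\le C_B|I|^{1-\alpha}\|u-\tilde u\|_{L^q_IL^p}.$$
Applying (2.4) on short intervals gives
$$\|u-\tilde u\|_{C_TL^2}\le C_{B,T,w}\Big(\|u(0)-\tilde u(0)\|_2+\|(f_\varepsilon-f_{\varepsilon'})(u)\|_{L^{q'}_TL^{p'}}\Big).\tag{2.5}$$
This proves uniqueness. Repeating the construction on $[s,t]$ with $2M$ in place of $M$, and decreasing $c$ accordingly, gives (2.3). ∎

Thus a solution continues as long as $K(u_t)$ stays bounded.

The solution of (1.1) also depends continuously on its datum in $H^1$. Indeed, if the data converge in $H^1$, then on an interval as in Lemma 4, (2.5) and (2.1) give $u_j\to u$ in $C_tL^p$. Write
$$\nabla\big(f(u_j)-f(u)\big)=f'(u_j)\nabla(u_j-u)+\big(f'(u_j)-f'(u)\big)\nabla u .$$
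The first term is absorbed as in the contraction. The second tends to $0$ in $L^{q'}L^{p'}$.

For $\varepsilon>0$, the map $f_\varepsilon:L^2\to H^2$ is Lipschitz on bounded sets. So (2.2) is an ordinary differential equation, and by conservation of mass it has a global solution $v\in C^1_tH^1$. This solution is adapted when $w=W$. Let $u^\varepsilon=S(w_t)v$ be the solution with datum $u_0$.

**Lemma 5.** If $\varepsilon_j\to0$ and $B=\liminf_j\sup_{[0,T]}K(u^{\varepsilon_j})<\infty$, then the solution $u$ of (1.1) exists on $[0,T]$ and $\sup_{[0,T]}K(u)\le B$.

*Proof.* Pass to a subsequence realizing the lower limit. On a compact subinterval of $[0,T]$ where $u$ exists, $f_\varepsilon(u)\to f(u)$ in $L^{q'}L^{p'}$. By (2.5), $u^{\varepsilon_j}\to u$ in $C_tL^2$ there. Lower semicontinuity gives $K(u_t)\le B$, so $u$ continues to time $T$. ∎

It therefore suffices to prove the bounds in Theorems 1 and 2 for $u^\varepsilon$, uniformly in $\varepsilon>0$. In Sections 3 and 4 we fix $\varepsilon>0$ and omit it from the notation. Implicit constants may depend on $m=\|u_0\|_2$, but not on $\varepsilon$.

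Put $\mathcal P(a,\phi)=P(JS(a)\phi)$, $z=JS(w_t)v_t$, and $(g_1,g_2)=\operatorname{Re}\int g_1\bar g_2$. Then
$$\tfrac{d}{dt}K(v_t)=2\mu\big(-\Delta z,\,if(z)\big)=2\mu\big(i\Delta z,\,f(z)\big),\qquad \partial_a\mathcal P(w_t,v_t)=p\big(f(z),\,i\Delta z\big).$$
Since $K(u_t)=K(v_t)$, we obtain the basic identity
$$\frac{d}{dt}K(u_t)=\frac{2\mu}{p}\,\partial_a\mathcal P(w_t,v_t).\tag{2.6}$$

## 3. Proof of Theorem 1

In this section $2\le\nu\le3$.

### 3.1. Estimates for the free flow

Define an exponent $r$ and functionals $G,R$ as follows.

- If $d\ge2$: $\;r=p$, $\;G(\phi)=\|\phi\|_p^{p-1}$, $\;R(\phi)=\|\phi\|_p^{p-2}$.
- If $d=1$: $\;r=\infty$, $\;G(\phi)=\|\phi\|_{p-1}^{p-1}$, $\;R(\phi)=\|\phi\|_{p-2}^{p-2}$.

Let $\beta=\beta(r)\in(0,1)$. In both cases $P$ and $G$ are $C^1$ on $H^1$, and
$$\|f(\phi)\|_{r'}=G(\phi),\qquad |DP(\phi)\psi|\lesssim G(\phi)\|\psi\|_r,\qquad |DG(\phi)\psi|\lesssim R(\phi)\|\psi\|_r .\tag{3.1}$$

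**Lemma 6.** Let $\lambda\ge1$, $\|\phi\|_2\le m$ and $\|\nabla\phi\|_2\le2\lambda$. Write $G(a)=G(S(a)\phi)$, and likewise for $P$ and $R$. Then:

1. $\int_{-1}^1R(a)\,da\lesssim1$.
2. $\sup_aG(a)\lesssim\lambda^{3-\beta}$ and $\int_{-1}^1G(a)\,da\lesssim\lambda^{1-\beta}$.
3. $\int_{-1}^1|a|^{-\beta}G(a)\,da\lesssim\lambda^{1+\beta}$.
4. $P(a)\lesssim\lambda^\beta G(a)$, and hence $\int_{-1}^1P(a)\,da\lesssim\lambda$.

*Proof.* (1) By Strichartz and Hölder, it suffices that $p-2=2\sigma$ does not exceed the Strichartz time exponent. For $d\ge2$ this means $2\sigma\le q$, that is, $\sigma\nu\le2\sigma+2$. This holds because $\nu\le3$ and $\sigma\le\frac32$. For $d=1$ it means $2\sigma\le4\sigma/(\sigma-1)$, that is, $\sigma\le3$.

(2) We have $G=\|\cdot\|_n^{p-1}$ with $n=p$ or $n=p-1$. In both cases
$$\theta:=(p-1)\beta(n)=\nu-\beta\le3-\beta .$$
By (2.1), $G(a)\lesssim\lambda^\theta$ and $\int G(a)^{2/\theta}da\lesssim1$. If $\theta\le2$, Hölder gives $\int_{-1}^1G\lesssim1$. Otherwise
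$$\int G\lesssim(\sup G)^{1-2/\theta}\lesssim\lambda^{\theta-2}\le\lambda^{1-\beta}.$$

(3) Use the first bound in (2) on $|a|\le\lambda^{-2}$, and the second on the rest of $[-1,1]$.

(4) For any $\psi\in H^1$, $P(\psi)\le\|f(\psi)\|_{r'}\|\psi\|_r$. Apply this to $S(a)\phi$ and use (2.1). ∎

### 3.2. An Itô formula

For $F\in\{P,G,R\}$ write $F_t(a)=F(JS(a)u_t)$. For $F\in\{P,G\}$ let
$$\mathcal NF_t(a)=DF\big(JS(a)u_t\big)\big[i\mu S(a)J^2f(Ju_t)\big]$$
be the derivative in the direction of the nonlinearity. By (3.1) and the dispersive estimate,
$$|\mathcal NP_t(a)|\lesssim|a|^{-\beta}G_t(a)\,G_t(0),\qquad |\mathcal NG_t(a)|\lesssim|a|^{-\beta}R_t(a)\,G_t(0).\tag{3.2}$$

Let $\kappa$ be compactly supported, smooth away from $0$, and equal near $0$ to either $|a|$ or $\operatorname{sgn}a$. Then $\kappa''$ is a distribution of order at most one. Because $J$ is smoothing, $F(JS(a)\phi)$ is $C^1$ on $\mathbb R\times H^1$ for $F\in\{P,G\}$. Hence
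$$\Lambda(b,\phi)=\int\kappa(a)F\big(JS(a+b)\phi\big)\,da$$
has continuous derivatives $\partial_b\Lambda$, $\partial_b^2\Lambda$ and $D_\phi\Lambda$. Since $v$ is adapted and $C^1$, Itô's formula applies to $\Lambda(W_t,v_t)$. With $\langle\cdot,\cdot\rangle$ denoting the pairing in $a$, it gives
$$d\langle\kappa,F_t\rangle=-\langle\kappa',F_t\rangle\,dW_t+\Big(\tfrac12\langle\kappa'',F_t\rangle+\langle\kappa,\mathcal NF_t\rangle\Big)dt .\tag{3.3}$$

### 3.3. The doubling estimate

**Proposition 7.** There are $h_0,C>0$, depending only on $d,\sigma,m$, with the following property. Let $\lambda\ge1$ and $0<h\le h_0$. Let $\tau$ be a stopping time with $K(u_\tau)=\lambda^2$ on $\{\tau<\infty\}$. Let $\tau^+$ be the first later time at which $K(u_t)=4\lambda^2$. Then, on $\{\tau<\infty\}$,
$$\mathbb P\big(\tau^+\le\tau+h^2\mid\mathcal F_\tau\big)\le C\big(\lambda^{-1}+h^{1/2}\big).\tag{3.4}$$

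*Proof.* Put $\tau'=\tau^+\wedge(\tau+h^2)$ and $\mathbb E_\tau=\mathbb E(\,\cdot\mid\mathcal F_\tau)$. On $[\tau,\tau']$, Lemma 6 applies to $\phi=Ju_t$. In particular, all stochastic integrals below have bounded integrands. Fix a smooth function $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ near $0$.

*Step 1: the space-time estimate.* We claim that
$$\mathbb E_\tau\int_\tau^{\tau'}G_t(0)\,dt\lesssim h\lambda^{1-\beta}.\tag{3.5}$$
Take $F=G$ and $\kappa(a)=|a|\chi(a/h)$ in (3.3), with $h\le1$. Then $0\le\kappa\le h$. Also $\frac12\kappa''$ is the Dirac mass at $0$ plus a function of size $O(h^{-1})$ supported in $[-h,h]$. Lemma 6(2) gives
$$0\le\langle\kappa,G_t\rangle\lesssim h\lambda^{1-\beta},\qquad \tfrac12\langle\kappa'',G_t\rangle=G_t(0)+O(h^{-1}\lambda^{1-\beta}).$$
By (3.2) and Lemma 6(1),
$$|\langle\kappa,\mathcal NG_t\rangle|\lesssim G_t(0)\int_{-h}^h|a|^{1-\beta}R_t(a)\,da\lesssim h^{1-\beta}G_t(0).$$
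The constant here does not depend on $\lambda$. Choose $h_0$ so that this term is at most $\frac12G_t(0)$. Integrating (3.3) over $[\tau,\tau']$ and taking expectations yields
$$\tfrac12\,\mathbb E_\tau\int_\tau^{\tau'}G_t(0)\,dt\lesssim h\lambda^{1-\beta}+h^2\cdot h^{-1}\lambda^{1-\beta}.$$
This is (3.5).

*Step 2: the corrected kinetic energy.* Now take $\kappa=\chi\operatorname{sgn}$ and define
$$\mathcal E_t=K(u_t)+\frac{2\mu}{p}\langle\kappa,P_t\rangle .$$
By Lemma 6(4), $|\mathcal E_t-K(u_t)|\lesssim\lambda$, and
$$\langle\kappa',P_t\rangle=2P_t(0)+O(\lambda),\qquad \tfrac12\langle\kappa'',P_t\rangle=-\partial_aP_t(0)+O(\lambda).$$
Identity (2.6) says that $dK(u_t)=\frac{2\mu}p\partial_aP_t(0)\,dt$. So the terms containing $\partial_aP_t(0)$ cancel in $d\mathcal E_t$. By (3.2) and Lemma 6, what remains is $d\mathcal E_t=A_t\,dt+B_t\,dW_t$ with
$$|A_t|\lesssim\lambda+\lambda^{1+\beta}G_t(0),$$
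$$B_t^2\lesssim\lambda^2+\lambda^{2\beta}G_t(0)^2\lesssim\lambda^2+\lambda^{3+\beta}G_t(0).$$
Now (3.5) gives
$$\mathbb E_\tau\int_\tau^{\tau'}|A_t|\,dt\lesssim h\lambda^2,\qquad \mathbb E_\tau\int_\tau^{\tau'}B_t^2\,dt\lesssim h\lambda^4 .$$
By the Itô isometry,
$$\mathbb E_\tau|K(u_{\tau'})-K(u_\tau)|\lesssim\lambda+h^{1/2}\lambda^2 .$$
On $\{\tau^+\le\tau+h^2\}$ this increment equals $3\lambda^2$. Markov's inequality gives (3.4). ∎

### 3.4. Conclusion

Given $k$, put $\eta=4^{-k-1}$. Choose $h\le h_0$ and $\lambda_*\ge1$ with $C(\lambda_*^{-1}+h^{1/2})\le\eta$. Then choose $\omega>0$ with $e^{-\omega h^2}\le\eta$. Let
$$\lambda_0=\max(\lambda_*,\|\nabla u_0\|_2),\qquad \tau_n=\inf\{t:K(u_t)\ge4^n\lambda_0^2\}.$$
Proposition 7 gives $\mathbb Ee^{-\omega\tau_{n+1}}\le2\eta\,\mathbb Ee^{-\omega\tau_n}$. Therefore $\mathbb P(\tau_n\le T)\le e^{\omega T}4^{-kn}2^{-n}$, and
$$\mathbb E\sup_{t\le T}K(u_t)^k\le\lambda_0^{2k}\Big(1+\sum_{n\ge0}4^{k(n+1)}\mathbb P(\tau_n\le T)\Big)\le\lambda_0^{2k}\big(1+2\cdot4^ke^{\omega T}\big).$$
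This bound is uniform in $\varepsilon$. Fatou's lemma along $\varepsilon_j\to0$, together with Lemma 5, proves Theorem 1. ∎

## 4. Proof of Theorem 2

Put $\zeta=(1-\gamma)/\rho<\frac14$. The hypothesis on $\sigma$ is $\nu\le4/(1+\zeta)$, which is equivalent to
$$(\nu-2)\,\frac{1+\zeta}{1-\zeta}\le2 .$$
Constants may now also depend on $w$ and $T$. Since $\rho>2$, Fourier inversion shows that $L_I\in C^1_c(\mathbb R)$ and, for $j=0,1$,
$$\|\partial_a^jL_I\|_\infty\lesssim\int|\xi|^j\min\big(|I|,\,|I|^\gamma|\xi|^{-\rho}\big)\,d\xi\lesssim|I|^{1-(j+1)\zeta}.\tag{4.1}$$

Fix $t_0<T$ and set
$$\lambda^2=1+K(u_{t_0}),\qquad \tau=c_1\lambda^{-(\nu-2)/(1-\zeta)},\qquad I=[t_0,t_0+\tau]\cap[0,T].$$
For a small constant $c_1\le1$, Lemma 4 applies on $I$ with $M=m+1$. It gives, for $s,t\in I$,
$$\|v_t\|_{2,\lambda}\lesssim1,\qquad \|v_t-v_s\|_{2,\lambda}\lesssim(|t-s|/\tau)^{1-\zeta}.$$
By (2.1) and $\alpha(p-q)=\nu-2$, we have $\|S(a)\phi\|_{L^p_{a,x}}^p\lesssim\lambda^{\nu-2}\|\phi\|_{2,\lambda}^p$. Hölder's inequality then gives
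$$\|\mathcal P(\cdot,v_s)\|_{L^1}\lesssim\lambda^{\nu-2},\qquad \|\mathcal P(\cdot,v_t)-\mathcal P(\cdot,v_s)\|_{L^1}\lesssim\lambda^{\nu-2}(|t-s|/\tau)^{1-\zeta}.\tag{4.2}$$

For $s<t$ in $I$, freeze $v$ at time $s$ and integrate by parts in $a$:
$$A_{s,t}:=\int_s^t\partial_a\mathcal P(w_{t'},v_s)\,dt'=-\int\mathcal P(a,v_s)\,\partial_aL_{[s,t]}(a)\,da .$$
By (4.1) and (4.2), $|A_{s,t}|\lesssim\lambda^{\nu-2}\tau^{1-2\zeta}$. For $s<s'<t$ the same bounds give
$$|A_{s,t}-A_{s,s'}-A_{s',t}|\lesssim\lambda^{\nu-2}\tau^{\zeta-1}|t-s|^{2-3\zeta}.$$

Let $\Sigma_j$ be the sum of the $A$'s over the partition of $[t_0,t]$ into $2^j$ equal intervals. Then
$$|\Sigma_{j+1}-\Sigma_j|\lesssim2^{-j(1-3\zeta)}\lambda^{\nu-2}\tau^{1-2\zeta},$$
which is summable in $j$. Since $\varepsilon>0$, the function $\partial_a\mathcal P$ is continuous, so $\Sigma_j\to\int_{t_0}^t\partial_a\mathcal P(w_s,v_s)\,ds$. By (2.6), for $t\in I$,
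$$|K(u_t)-K(u_{t_0})|\lesssim\lambda^{\nu-2}\tau^{1-2\zeta}\lesssim\tau\,\lambda^{(\nu-2)(1+\zeta)/(1-\zeta)}\le\tau\lambda^2 .$$
Thus $1+K(u_t)\le e^{C\tau}(1+K(u_{t_0}))$ on $I$.

Iterate this from $t_0=0$. For fixed $\varepsilon>0$, $K(u_t)$ is bounded on $[0,T]$, so finitely many steps cover $[0,T]$. Their lengths $\tau$ sum to at most $T+1$. Hence
$$1+K(u_t)\le e^{C(T+1)}\big(1+K(u_0)\big)\qquad(0\le t\le T),$$
uniformly in $\varepsilon$. Lemma 5 completes the proof. ∎

## 5. Proof of Theorem 3

Here $\nu>4$, so (1.2) forces $d\le3$ and $\sigma>1$. Complex conjugation replaces $(w,\mu)$ by $(-w,-\mu)$, so we may take $\mu=1$.

We build $w$ in stages. In each stage it oscillates rapidly, so that the solution follows an averaged equation. A virial identity for that equation forces concentration.

### 5.1. The virial identity

Let $Y=\{\phi\in H^2:x\phi\in L^2\}$. Since $xS(a)=S(a)(x-2ia\nabla)$, the group $S(a)$ is strongly continuous on $Y$. Since $f\in C^3$ and $H^2\subset L^\infty\cap W^{1,4}$, the vector field
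$$X_a(\phi)=iS(-a)f(S(a)\phi)$$
is continuous from $\mathbb R\times Y$ to $Y$. On bounded sets it is bounded and Lipschitz in $\phi$. Equation (1.1) becomes the differential equation $\dot v=X_{w_t}(v)$ in $Y$.

For $a$ in a bounded interval $I$,
$$\|X_a(\phi)\|_Y\lesssim\|S(a)\phi\|_\infty^{2\sigma}\|\phi\|_Y,\qquad \int_I\|S(a)\phi\|_\infty^{2\sigma}\,da\lesssim\|\phi\|_{H^1}^{2\sigma}.\tag{5.1}$$
The first bound uses $\|\nabla\phi\|_4^2\lesssim\|\phi\|_\infty\|\phi\|_{H^2}$. For the second, choose $r\ge2$ with $r>d$ and $\beta(r)\le1/\sigma$. This is possible because $\sigma<2$ when $d=3$. Then use $W^{1,r}\subset L^\infty$ and Strichartz.

Let $V_b(\phi)=\|xS(b)\phi\|_2^2$. With $z=S(a)\phi$,
$$V_b(\phi)=\|xz\|_2^2+4(b-a)\operatorname{Im}\!\int\bar z\,x\cdot\nabla z+4(b-a)^2K(z).$$
In the direction $\dot z=if(z)$, the first term is constant. The integral in the second term has derivative
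$$\int|z|^2\,x\cdot\nabla|z|^{2\sigma}=-\frac{2\nu}pP(z).$$
The derivative of $K$ is computed as in (2.6). Writing $P_a=P(S(a)\phi)$, we obtain
$$DK(\phi)[X_a(\phi)]=\tfrac2p\,\partial_aP_a,\qquad DV_b(\phi)[X_a(\phi)]=\tfrac8p\big((b-a)^2\partial_aP_a-\nu(b-a)P_a\big).\tag{5.2}$$

### 5.2. The averaging density

Take an infinitely irregular continuous function, which exists by [12]. It is not constant. Restricting it to an interval between a minimum and a maximum, and making affine changes, we obtain an infinitely irregular $g:[0,1]\to[0,1]$ with $g(0)=0$ and $g(1)=1$.

Fix $k$ with $2<k<\nu-2$. This is where $\nu>4$ is essential. For $\delta>0$ define the probability densities
$$\psi_0(y)=(k+1)y^k\,\mathbf 1_{[0,1]}(y),\qquad \psi(y)=\int_0^1\psi_0\big(y-\delta g(t)\big)\,dt .$$
The function $\psi$ is supported in $[0,1+\delta]$. It is smooth, because $g$ has a smooth local time.

We claim that there are $A\ge2$ and $C_0$, independent of $\delta$, such that
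$$(\nu-2)y\psi-(y^2+\delta^2)\psi'\ \ge\ 2\delta\psi-C_0\delta^{k+1}\mathbf 1_{[0,A\delta]}.\tag{5.3}$$
As measures, $\psi_0'\le k\psi_0/y$. Hence $\psi'\le k\psi/(y-\delta)$ for $y>\delta$. For $y\ge A\delta$, the left side of (5.3) is therefore at least
$$\Big(\nu-2-k\,\frac{1+A^{-2}}{1-A^{-1}}\Big)y\psi,$$
which is at least $2\delta\psi$ if $A$ is large. On $[0,A\delta]$ we have $0\le\psi\le(k+1)(A\delta)^k$ and $\psi'\le k(k+1)(A\delta)^{k-1}$. This proves (5.3).

Put $C_1=4^kC_0$, and fix $\delta$ so small that
$$A\delta\le\tfrac18,\qquad C_1\delta^{k-2}\le\tfrac14 .$$

### 5.3. One stage of the averaged equation

Let $s_n=n^{-2}$, $b_1=0$ and $b_{n+1}=b_n+\frac12s_{n+1}$. For $\phi\in Y\setminus\{0\}$ define
$$Q_n(y)=P\big(S(b_n-s_ny)\phi\big),\qquad \mathcal H_n(\phi)=\int\psi\,Q_n\,dy,$$
$$\mathcal V_n=V_{b_n}+4\delta^2s_n^2K,\qquad \Theta_n=\mathcal V_n/\mathcal H_n .$$
The ratio $\Theta_n$ is positive and continuous. Consecutive stages are related by
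$$\mathcal V_{n+1}\le\delta^{-2}\mathcal V_n,\qquad \int_0^{A\delta}Q_n\,dy\le4^k\mathcal H_{n+1}.\tag{5.4}$$
The first inequality follows from $V_{b_{n+1}}\le2V_{b_n}+2s_{n+1}^2K$. For the second, note that $Q_n(y)=Q_{n+1}(y')$ with $y'=\frac12+(s_n/s_{n+1})y$, where $1\le s_n/s_{n+1}\le4$. If $0\le y\le A\delta$, then $\frac12\le y'\le1$, and there $\psi(y')\ge4^{-k}$.

**Lemma 8.** Let $\phi\in Y\setminus\{0\}$, and let $\bar v$ solve
$$\dot{\bar v}=\int\psi(y)\,X_{b_n-s_ny}(\bar v)\,dy,\qquad \bar v(0)=\phi.\tag{5.5}$$
There is a time $0\le t_n\le\frac p{8\delta}n^2\Theta_n(\phi)$ such that $\bar v$ exists on $[0,t_n]$ and
$$\Theta_{n+1}(\bar v(t_n))\le\tfrac14\Theta_n(\phi).$$

*Proof.* The right side of (5.5) is $i/p$ times the $L^2$ gradient of $\mathcal H_n$. So $\mathcal H_n$ is conserved. The mass is conserved too. By (5.1) and Gronwall's inequality, $\bar v$ continues in $Y$ as long as $K(\bar v)$ stays bounded.

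Use (5.2), integrate by parts in $y$, and then apply (5.3) and (5.4):
$$\frac d{dt}\mathcal V_n=-\frac{8s_n}p\int\big[(\nu-2)y\psi-(y^2+\delta^2)\psi'\big]Q_n\,dy\le-\frac{8\delta s_n}p\big(2\mathcal H_n-C_1\delta^k\mathcal H_{n+1}\big).$$
As long as $C_1\delta^k\mathcal H_{n+1}(\bar v)<\mathcal H_n(\phi)$, the quantity $\mathcal V_n$ decreases at rate at least $\frac8p\delta s_n\mathcal H_n(\phi)$. In particular $K$ stays bounded, and the solution continues.

Since $\mathcal V_n\ge0$, this condition fails at a first time $t_n\le\frac p{8\delta s_n}\Theta_n(\phi)$. At that time (5.4) gives
$$\Theta_{n+1}(\bar v(t_n))\le C_1\delta^{k-2}\Theta_n(\phi)\le\tfrac14\Theta_n(\phi).\qquad∎$$

### 5.4. Realizing a stage by a path

For a path $w$ on a bounded interval, put
$$N_\rho(w)=\sup_{I,\xi}\,\langle\xi\rangle^\rho\Big|\int_Ie^{i\xi w_t}\,dt\Big| .$$
This quantity is subadditive under concatenation. By interpolation with the trivial bound $|I|$, a continuous path is infinitely irregular exactly when every $N_\rho$ is finite.

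Call a path $t\mapsto a+s\,g(t/\eta)$ on $[0,\eta]$, with $s\ne0$, an *arc*. It satisfies
$$N_\rho\le\eta\,\max(1,|s|^{-\rho})\,N_\rho(g).\tag{5.6}$$
Any two distinct points can be joined by an arc of arbitrarily short duration.

Let $\phi$ and $t_n$ be as in Lemma 8. Choose a sequence $(z_l)$ in $[0,1]$ equidistributed with respect to $\psi_0\,dy$. Divide $[0,t_n]$ into $j$ equal intervals. On the $l$-th interval, let $w^j$ be the arc $b_n-s_n(z_l+\delta g)$, rescaled to that interval. We call these the *main arcs*. If $t_n=0$ there are none.

We claim that, as $j\to\infty$,
$$\sup_{t\le t_n}\Big\|\int_0^t\Big(X_{w^j_s}(\bar v_s)-\int\psi(y)X_{b_n-s_ny}(\bar v_s)\,dy\Big)ds\Big\|_Y\longrightarrow0 .$$
If $\bar v$ is replaced by a constant, this follows from equidistribution and the definition of $\psi$. The general case follows by approximating $\bar v$ uniformly by step functions. By Gronwall's inequality, the solution of $\dot v=X_{w^j_t}(v)$ with datum $\phi$ exists on $[0,t_n]$ for large $j$, and converges to $\bar v$ in $C_tY$. Fix $j$ so that
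$$\Theta_{n+1}(v(t_n))<\tfrac12\Theta_n(\phi).$$

Now insert finitely many *connecting arcs*, so that the path becomes continuous, starts at $b_n$ and ends at $b_{n+1}$. As their durations tend to $0$, their effect on the final value of $v$ tends to $0$, because $X$ is bounded and Lipschitz on bounded sets. Using (5.6), choose them so short that:

- their total duration is at most $2^{-n}$;
- the sum of their $N_n$ values is at most $2^{-n}$;
- the final value $\phi'$ of $v$ still satisfies $\Theta_{n+1}(\phi')\le\frac12\Theta_n(\phi)$.

The resulting path is stage $n$. Its values lie in $[b_n-2s_n,\,b_{n+1}]$.

### 5.5. Conclusion

Start from $\phi_1=u_0$ and concatenate the stages. Let $\phi_n$ be the value of $v$ at the start of stage $n$. Then
$$\Theta_n(\phi_n)\lesssim2^{-n},\qquad t_n\lesssim n^22^{-n}.$$
So the total duration $T^*$ is finite. Since $b_n$ converges and $s_n\to0$, the path $w$ extends continuously to $T^*$.

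Fix $\rho$. By (5.6), the main arcs contribute to $N_\rho(w)$ at most
$$N_\rho(g)\sum_nt_n(\delta s_n)^{-\rho}\lesssim_\rho\sum_nn^{2+2\rho}2^{-n}<\infty .$$
The connecting arcs of a stage $n\ge\rho$ contribute at most $2^{-n}$, and only finitely many other connecting arcs remain. Thus $w$ is infinitely irregular on $[0,T^*]$. Extend it beyond $T^*$ by translated copies of $g$.

Finally, $\mathcal V_n\ge4\delta^2s_n^2K$, while $\mathcal H_n(\phi_n)\lesssim K(\phi_n)^{\nu/2}$ by (2.1) and conservation of mass. Therefore
$$K(\phi_n)^{\nu/2-1}\gtrsim\frac{s_n^2}{\Theta_n(\phi_n)}\gtrsim n^{-4}2^n\longrightarrow\infty .$$
The function $u=S(w_t)v\in C([0,T^*);Y)$ is the unique solution of (1.1), and its $H^1$ norm is unbounded as $t\uparrow T^*$. ∎

## 6. What remains open

Two cases are not decided here: Brownian modulation with $\sigma>3/d$, and infinitely irregular modulation at $\sigma=4/d$.

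The following heuristic, which is not used in any proof, suggests that $3/d$ is a real threshold for Proposition 7. Consider a wave packet of unit mass that focuses to width $\lambda^{-1}$. In unit time, Brownian motion spends time of order $\lambda^{-2}$ within distance $\lambda^{-2}$ of the focal value. During that time $P\sim\lambda^\nu$. The martingale part of $\mathcal E$ then has quadratic variation of order $\lambda^{2\nu-2}$. This exceeds $K^2\sim\lambda^4$ exactly when $\nu>3$. Beyond that point the kinetic energy should change substantially in very short times, so the rest of the conjecture, if true, would need a different mechanism.
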